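# Coupled standard maps have large Lyapunov exponents with arbitrarily small noise, or none

Claude

*Autonomous unpublished manuscript*

**Abstract.** Blumenthal, Xue and Yang proved that $N$ coupled standard maps with large parameter $K$ have $N$ Lyapunov exponents of order $\log K$, provided the noise randomizes tangent planes and is not too small. For symplectic couplings we obtain exponents of this size under additive noise of any law, and in particular, on most of the phase space, with no noise. The mean sum of the positive exponents is determined up to $O(K^{-c})$. For a single standard map this proves Chirikov's entropy asymptotics $\log(K/2)+o(1)$.

## 1. Results

Let $\mathbb T=\mathbb R/2\pi\mathbb Z$, let $N\ge1$, and let $\Theta,\Theta_1$ be real trigonometric polynomials on $\mathbb T^N$. Consider the symplectic map of $\mathbb T^{2N}$
$$F(x,y)=(f(x)-y,\;x),\qquad f(x)=2x+K\nabla\Theta(x)+\nabla\Theta_1(x).$$
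Write $x=(x^1,\dots,x^N)$ and $\Psi=D^2\Theta$. We assume one of two hypotheses.

**(W)** $\Theta=-\sum_a\cos x^a$ and $\Theta_1=\sum_{a<b}\mu_{ab}\cos(x^a-x^b)$, with arbitrary real $\mu_{ab}=\mu_{ba}$. These are the symplectic coupled standard maps of [BXY20], with $K=2\pi L$.

**(S)** $\Theta_1$ is arbitrary, and $\Theta$ has two properties.

- It is *irreducible*: its frequencies span $\mathbb R^N$ and do not all lie in the union of two complementary proper subspaces.
- It is *not antisymmetric*: $\Theta(Bx+x_0)+\Theta(x)$ is nonconstant for all $B\in GL_N(\mathbb R)$ and $x_0$.

The second property holds if $\Theta$ has nonzero third central moment. So (S) holds on an open dense set of trigonometric polynomials of any given degree at least 2. It also holds for the strongly coupled standard maps, $\Theta=-\sum\cos x^a+\sum_{a<b}\mu_{ab}\cos(x^a-x^b)$, if $N\ge2$, all $\mu_{ab}\ge0$, and the graph $\{\mu_{ab}\neq0\}$ is connected. This includes the strong coupling example of [BXY20].

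We compose the maps $F+\omega_n$, where the $\omega_n\in\mathbb T^{2N}$ are independent with an **arbitrary** common law $\nu$. The deterministic case $\nu=\delta_0$ is allowed. The symbols $\mathbb P,\mathbb E$ refer to the noise and an independent uniform initial point. The Lyapunov exponents are $\pm\lambda_1,\dots,\pm\lambda_N$, with $\lambda_1\ge\dots\ge\lambda_N\ge0$.

**Theorem.** *Assume (W) or (S). The following hold, with constants independent of $\nu$.*

*(a) There is $c>0$ such that for all large $K$,*
$$\Big|\,\mathbb E\sum_{i=1}^N\lambda_i-N\log K-\frac1{(2\pi)^N}\int_{\mathbb T^N}\log|\det\Psi|\,\Big|\le K^{-c}.$$

*(b) For each $\alpha\in(0,1)$ there is $c_\alpha>0$ such that $\mathbb P(\lambda_N<\alpha\log K)\le K^{-c_\alpha}$ for all large $K$.*

*(c) In case (W), $\sup_\nu\mathbb E|\lambda_i-\log(K/2)|\to0$ as $K\to\infty$, for each $i\le N$.*

### Previous results

For one standard map, Blumenthal, Xue and Young [BXY17] proved $\lambda_1\ge\alpha\log K$ under additive noise no smaller than roughly $\exp(-K^{1-\delta})$.

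For general $N$, Blumenthal, Xue and Yang [BXY20] proved $\lambda_N\ge\alpha\log K$. Their noise must have a bounded density on the Grassmann bundle, and the bound imposes a similar limit on its size. They left additive noise open and described the noiseless case as out of reach. Skew products over Anosov maps were treated in [BC, Ca].

In 2026 OpenAI [O] proved that the deterministic standard map ($N=1$) has positive metric entropy for all large $K$. Slijepčević [Sl] then showed that the entropy is $\log K+O(1)$, and that $\{\lambda_1<\alpha\log K\}$ has area $O(1/\log K)$. I know of no such result for coupled maps.

### What is new

1. **No noise is needed, for any $N$.** The deterministic map has $2N$ nonzero exponents outside a set of volume $K^{-c}$. By Pesin's formula, (a) gives its metric entropy.
2. **Additive noise of every size is covered.** Let the noise be uniform on $[-\varepsilon,\varepsilon]^N\times\{0\}$. Two steps give a density that is positive on a ball of fixed radius about the unperturbed image. Hence volume is ergodic and the $\lambda_i$ are constants. Since $\lambda_1\le\log K+O(1)$, part (a) gives $\lambda_i=\log K+O(1)$, uniformly in $\varepsilon>0$. In case (W), $\lambda_i=\log(K/2)+o(1)$.
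3. **The estimates are sharper even for $N=1$.** The entropy of the standard map is $\log(K/2)+O(K^{-c})$, the value predicted by Chirikov [Ch]. The exceptional area $O(1/\log K)$ becomes a power of $1/K$.

The theorem does not formally contain that of [BXY20], which also allows nonsymplectic maps and uses a different class of noise. Our constants are not explicit.

The plan of combining a cancellation estimate with a bridge estimate is due to [O], and is also used in [Sl]. Section 4 adapts the bridge argument of [O]. The Dirichlet expansion, matched scales, reciprocal cosines and nested covers below also have scalar prototypes in [O]. The new steps are the treatment of cancellations of every rank (Sections 5 and 6) and an induction on scales that gives power bounds (Section 3).

## 2. The deficit

Throughout, $K$ is large in terms of all chosen constants. Constants $C$ never depend on $K$, $\nu$ or time indices. In case (W) the system is a product over the components of the coupling graph. The theorem passes to products, so we assume that this graph is connected.

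Extend the noise to negative times. The positions satisfy $x_{l+1}+x_{l-1}=f(x_l)+c_l$, where $c_l$ depends only on $\omega_l,\omega_{l-1}$. Given the noise, each *state* $z_l=(x_{l+1},x_l)$ is uniform, so $(x_l)$ is stationary. We lift orbits to $\mathbb R^N$ when we vary them.

Put $V=Df=K\Psi+W$, where $W=2I+D^2\Theta_1$, and $V_l=V(x_l)$. A *solution* is a sequence of vectors or matrices with $u_{l+1}+u_{l-1}=V_lu_l$. Write $\mathbf u_l=(u_{l+1},u_l)$ and $\mathbf u_b=A_{a,b}\mathbf u_a$. The matrices $A_{a,b}$ form the derivative cocycle, with factors $A(x)=\begin{pmatrix}V(x)&-I\\ I&0\end{pmatrix}$.

The Wronskian $\{u,v\}=u_l^{\mathsf T}v_{l+1}-u_{l+1}^{\mathsf T}v_l$ of two solutions is constant. The reflection $l\mapsto1-l$ preserves the form of the equations and reverses the sign of the Wronskian. So each statement has a *mirror image*.

Fix $M=C_0K\ge K$ such that $K\|\Psi\|,\|A^{\pm1}\|,\|DV\|\le M$ for complex $x$ with $|\operatorname{Im}x|\le1$. Define the *deficit* and its density by
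$$s(a,b)=N(b-a)-\log_M\|\wedge^NA_{a,b}\|,\qquad \bar s(a,b)=s(a,b)/(b-a).$$

**(D1)** We have $0\le\bar s\le N$, and $s$ is superadditive. Lengthening an interval by one step increases $s$ by at most $2N$.

**(D2)** If $k$ steps expand volume on a $d$-plane by at least $M^{dk-t}$, they expand each of its vectors by at least $M^{k-t}$. In particular, the $N$-th singular value of $A_{a,b}$ is at least $M^{b-a-s(a,b)}$. The next singular value is its reciprocal.

**(D3)** Suppose two orbits with the same noise have states within $M^{-4\ell}$ at some time in an interval of length $\ell$. Then their deficits on any subinterval differ by at most 1. Indeed, the two products satisfy $\|A^{-1}A'-I\|\le\ell M^{-\ell}$.

**(D4)** (Pliss) Call $[p-k,p]$ a *$\gamma$-witness* for $p$ if $s(p-k,p)>\gamma k$. At most $s(a,b)/\gamma$ times have a $\gamma$-witness inside $[a,b]$. To see this, choose nonoverlapping witnesses greedily from the right. The same holds for any nonnegative superadditive function.

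Call $x$ *$\tau$-critical* if the least singular value of $\Psi(x)$ is below $M^{-\tau}$. Here $\tau\in(0,1/2]$ is fixed. If $x_{p+1}$ is $\tau$-critical, then $s(p,p+1)\ge\tau/2$.

A nonzero trigonometric polynomial $g$ satisfies $\operatorname{vol}\{|g|\le t\}\le Ct^{c_1}$ for some $c_1>0$. We have $\det\Psi\not\equiv0$ (for (S), see Section 5.2). So the $\tau$-critical set has measure at most $CM^{-c_1\tau}$.

**Lemma 1.** *(i) Suppose $s(0,k)\le k/100$ for $1\le k\le b$. Then solutions in the most contracted $N$-plane of $A_{0,b}$ satisfy $|u_k|\le M^{-0.95k}|u_0|$ for $0\le k\le b$.*

*(ii) Suppose $p$ has no $\frac1{100}$-witness in $[a,p]$, and $x_{p+1}$ is not $\tau$-critical. Then*
$$\|\wedge^NA_{a,p+1}\|\ge(1-CM^{-1/2})K^N|\det\Psi(x_{p+1})|\,\|\wedge^NA_{a,p}\|,\tag{1}$$
*and hence*
$$s(a,p+1)-s(a,p)\le2N\tau.\tag{2}$$

*Proof.* (i) Let $E_k$ be the most contracted $N$-plane of $A_{0,k}$. A unit $v\in E_{k+1}$ has $|A_{0,k}v|\le M^{1-0.99(k+1)}$, so $\operatorname{dist}(v,E_k)\le M^{-1.97k}$ by (D2). Summing, a unit $v\in E_b$ has $\operatorname{dist}(v,E_k)\le2M^{-1.97k}$. Therefore $|A_{0,k}v|\le3M^{-0.97k}$. The case $k=1$ gives $|\mathbf u_0|\le2|u_0|$, and (i) follows.

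(ii) By the mirror image of (i), $A_{a,p}$ maps its most expanded $N$-plane to a graph $\{(v,Gv)\}$ with $\|G\|\le M^{-0.95}$. If $p=a$, take $G=0$. The next step multiplies volume on this graph by at least $|\det(V_{p+1}-G)|\det(I+G^{\mathsf T}G)^{-1/2}$. ∎

## 3. Proof of the theorem from two estimates

The following propositions are proved in Sections 4 and 6. Their thresholds on $w$ and $n$ do not depend on $K$.

**Proposition 2 (bridges).** *Let $\beta=10^{-4}$, and fix Lipschitz functions $\phi_1,\phi_2:\mathbb R\to[0,1]$. For large $w$ and $n\ge100w$,*
$$\mathbb E\big[\mathbf 1_{\bar s(0,n)\le\beta}\,\phi_1(\bar s(0,w))\,\phi_2(\bar s(n-w,n))\big]\le C\prod_{i=1}^2\Big(\mathbb E\phi_i(\bar s(0,w))+\frac1w\Big).$$

**Proposition 3 (cancellations).** *There is $\delta_*>0$ such that for large $n$ and $0\le p\le n$,*
$$\mathbb P\big(s(0,p)+s(p,n)\le\delta_*n,\ \ s(0,n)>n/100\big)\le e^{-n}.$$

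In this section, witnesses are $\frac1{100}$-witnesses. Let $b_m$ be the probability that $0$ has a witness of length at most $m$, and let $b_\infty=\sup b_m$.

**Proposition 4.** *For some $c>0$ we have $b_\infty\le K^{-c}$.*

*Proof.* Put $\kappa=\min(\beta/512,\delta_*/(10N))$. Take $\kappa_1>0$ sufficiently small in terms of $\kappa$, and put $\tau=\kappa_1/(64N)$. Let $m_0$ be a power of 2 comparable to $M^{c_1\tau/2}$. All scales below are powers of 2.

Call a time *covered at scale $m$* if it lies in an interval of length $m$ with $\bar s\le\kappa$. Set
$$e_m=1/m_0+\mathbb P(0\text{ is uncovered at some scale in }[m_0,m]).$$
Choose Lipschitz functions $\chi,\phi:\mathbb R\to[0,1]$ as follows. Let $\chi=1$ on $[\kappa_1/2,\beta/2]$ and $\chi=0$ outside $[\kappa_1/4,\beta]$. Let $\phi=0$ below $\kappa_1/16$ and $\phi=1$ above $\kappa_1/8$. Set
$$I_w=\mathbb E\chi^2(\bar s(0,w))+1/w,\qquad J_w=\mathbb E\phi(\bar s(0,w))+1/w.$$

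*Step 1: the first scale.* If no site in $[-m_0,m_0]$ is $\tau$-critical, then (2) and induction on length give $\bar s\le2N\tau$ on all its subintervals. Hence $e_{m_0},b_{m_0}\le C/m_0$.

*Step 2.* We show that for $m\geq m_0$,
$$b_m\le Ce_m,\qquad J_w\le Ce_m\quad(m_0/128\le w\le m).\tag{3}$$
Let $[-k,0]$ be a witness with $m_0<k\le m$, and take the scale $m'\in[k,2k)$. In $[-k,0]$, let $p_1$ be the last time with $s(-k,p_1)\le\kappa m'$, and $p_2$ the first time with $s(p_2,0)\le\kappa m'$. An interval of length $m'$ that meets $[-k,0]$ contains $-k$ or $0$. So all times $p_1<p<p_2$ are uncovered at scale $m'$.

If there are fewer than $\kappa k$ such times, (D1) gives $s(-k,p_1)+s(p_1,0)\le\delta_*k$. By Proposition 3 this has total probability at most $\sum_{k>m_0}(k+1)e^{-k}$. Otherwise, a proportion $\kappa$ of $(-k,0]$ is uncovered at some scale in $[m_0,m]$. By the maximal ergodic inequality, this happens for some $k$ with probability at most $e_m/\kappa$. Thus $b_m\le Ce_m$.

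By (2) and (D1), $s(0,w)\le2N\tau w+2N\mathcal B$. Here $\mathcal B$ counts the $p\in[0,w)$ that have a witness of length at most $w$, or for which $x_{p+1}$ is $\tau$-critical. Markov's inequality gives the second bound in (3).

*Step 3.* We show that, with $w=m/128$,
$$e_{2m}\le e_m+CI_wJ_w.\tag{4}$$

First we make a gluing claim. *Suppose $s(a,b)\le\frac32\kappa m$, $b\le b'\le b+m$, and $\bar s(p-w,p)\le\kappa_1$ for $b\le p<b'$. Then $s(a,b')\le s(a,b)+\kappa m/2$.*

As long as $s(a,p)\le2\kappa m$, witnesses in $[a,p]$ have length at most $200\kappa m\le w/2$. By (D4), applied in at most 256 windows, at most $200\kappa_1m$ times in $[b,b')$ have so short a witness. Put $\tau_0=\kappa/(8N)$. At most $2\kappa_1m/\tau_0+1$ sites in $(b,b']$ are $\tau_0$-critical. These exceptional steps add at most $\kappa m/4$ to the deficit if $\kappa_1$ is small. By (2), the other steps add at most $\kappa m/4$. Induction on $p$ proves the claim.

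Now suppose $0\in[a,b]$, $b-a=m$ and $s(a,b)\le\kappa m$, but $0$ is uncovered at scale $2m$. By the claim, there is a first $b'\in[b,b+m)$ with $\bar s(b'-w,b')>\kappa_1$. Likewise there is a last $a'\in(a-m,a]$ with $\bar s(a',a'+w)>\kappa_1$. The claim and its mirror image give $s(a',b')\le2\kappa m$.

Move each of $a',b'$ inward by any amount up to $\kappa_1w/(4N)$. This gives at least $m^2/C$ intervals in $[-2m,2m]$ of length at least $100w$. Each has $\bar s\le\beta$, and both its end windows of length $w$ have density in $[\kappa_1/2,\beta/2]$. Proposition 2 and Markov's inequality give (4).

*Step 4.* We show that if $e_m\le m_0^{-1/2}$, then
$$\sum_{m_0/128\le k\le m}I_k\le C.\tag{5}$$
Let $t$ be the density on an interval, and $t',t''$ the densities on its halves. Then $t\ge(t'+t'')/2$. For $g(t)=4Nt-t^2$, this implies
$$g(t)-\tfrac12\big(g(t')+g(t'')\big)\ge\tfrac12(t-t')^2,$$
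and the same with $t''$ on the right. By stationarity, the expectations of the left side telescope over scales.

Now let $t=\bar s(0,k)$, and let $t_1,t_2$ be the densities on the end windows of length $k/128$. Applying the last observation to seven successive halvings shows that the numbers $v_k=\mathbb E[(t-t_1)^2+(t-t_2)^2]$ have sum at most $C$. Also
$$\chi^2(t)\le2\cdot\mathbf 1_{t\le\beta}\,\chi^2(t_1)\phi(t_2)+C(t-t_1)^2+C(t-t_2)^2.$$
Proposition 2 and (3) give $I_k\le Ce_mI_{k/128}+Cv_k+1/k$ for $m_0\le k\le m$. Summing and absorbing the first term proves (5).

*Step 5.* If $e_m\le m_0^{-1/2}$, then (3), (4) and (5) give
$$e_{2m}\le e_{m_0}\prod_{m_0\le k\le m}(1+CI_{k/128})\le C/m_0\le m_0^{-1/2}.$$
By induction this holds at all scales. So $b_\infty\le C/m_0$ by (3). ∎

*Proof of the Theorem.* (a) We have $\frac1n\log\|\wedge^NA_{0,n}\|\to\sum\lambda_i$, with bounded convergence. For $a=0$ and each $p$, inequality (1) fails with probability at most $b_\infty+CM^{-c_1/2}$. When it fails, the logarithmic loss is at most $2N\log M$. Summing over $p$ gives the lower bound.

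For the upper bound, use $\|\wedge^NA(x)\|\le K^N(|\det\Psi(x)|+C/K)$ and the integrability of a small negative power of $|\det\Psi|$.

(b) Take $\tau=(1-\alpha)/(4N)$ in (2). Then $\lim\bar s(0,n)\le(1-\alpha)/2+2N\mathcal F$, where $\mathcal F$ is the frequency of exceptional steps. We have $\mathbb E\mathcal F\le b_\infty+CM^{-c_1\tau}$. Apply Markov's inequality and (D2).

(c) For fixed $n$, the vector $(x_1,\dots,x_n)$ becomes uniform as $K\to\infty$, uniformly in the noise. To see this, fix the noise and $x_0$. As a function of $x_1$, the position $x_j$ ($j\ge2$) has derivative $K^{j-1}(\Psi(x_{j-1})\cdots\Psi(x_1)+O(1/K))$ and second derivative $O(K^{2j-3})$. On cubes of side about $K^{-j+5/4}$, the earlier positions are therefore constant up to $o(1)$, and $x_j$ is affine up to $o(1)$. For all but a proportion $o(1)$ of the cubes, the image has width at least $K^{1/8}$ in every direction. So it equidistributes, and induction on $j$ proves the assertion.

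In case (W), $\|A_{0,n}\|\le K^n(\max_a\prod_l|\cos x_l^a|+C_n/K)$. The function $\log|2\cos|$ has mean zero and finite variance. By subadditivity,
$$\mathbb E\big(\lambda_1-\log\tfrac K2\big)_+\le\mathbb E\big(\tfrac1n\log\|A_{0,n}\|-\log\tfrac K2\big)_+\le Cn^{-1/2}+o(1).$$
So the positive parts of all $\lambda_i-\log(K/2)$ tend to 0 in mean. By (a), so do the negative parts. ∎

## 4. Proof of the bridge estimate

For $p<b$, let $G^+(p,b)$ be the following event: there is a unique matrix solution with $U_p=I$ and $U_b=0$, and it satisfies $\|U_l\|\le M^{-0.9(l-p)}$ for $p\le l\le b$. Let $G^-(a,p)$ be the mirror event, with $U_{p+1}=I$ and $U_a=0$.

*Reduction.* Suppose $\bar s(0,n)\le\beta$. By (D4), at least half of the $p\in[n/3,2n/3]$ satisfy the hypothesis of Lemma 1(i) on $[p,n]$ and its mirror image on $[0,p]$. For such $p$, let $U$ be the decaying matrix solution given by that lemma, with $U_p=I$. Let $Y$ be the solution with $Y_p=0$ and $Y_{p+1}=I$.

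The plane of $Y$ is uniformly transverse to that of $U$, so $A_{p,n}$ expands its volume by at least $M^{N(n-p)-\beta n-1}$. Hence all but $2\beta n+2$ steps expand this volume by at least $M^{N-1/2}$. If the step from $b-2$ to $b-1$ does so, (D2) gives
$$|Y_b\xi|\ge\tfrac12|\mathbf Y_{b-1}\xi|\ge M^{b-p-\beta n-3}|\xi|.$$
If also $b\ge0.99n$, the solution $U_l-Y_lY_b^{-1}U_b$ shows that $G^+(p,b)$ holds.

Thus $G=G^-(a,p)\cap G^+(p,b)$ holds for at least an eighth of the triples $(a,p,b)$ in $[0,0.01n]\times[n/3,2n/3]\times[0.99n,n]$. By averaging, it suffices to prove the estimate with the indicator of $G$, for one such triple. Fix the noise, shift time so that $p=0$, and take $z=(x_1,x_0)\in Q^2$, where $Q=[0,2\pi]^N$.

*Leaves.* Let $z\in G^+$. Move $x_0$ at unit speed along a segment in $Q$, keeping $x_b$ fixed. This is the differential equation $\dot x_1=U_1\dot x_0$, where $U$ now denotes the solution with $U_0=I$ and $U_b=0$. It is defined wherever $\det Y_b\ne0$, and $\dot x_l=U_l\dot x_0$ along it.

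The Green matrix of the symmetric Dirichlet problem on $(0,b)$ has blocks $Y_lU_k^{\mathsf T}$ for $l\le k$. Also $\|Y_l\|\le M^{l-1}$. As long as $\|U_l\|\le2M^{-0.9l}$ for all $l$, we have $\|\dot V_l\|\le2M^{1-0.9l}$, and therefore
$$\|\dot U_k\|\le\sum_{0<l<b}\|Y_{\min(k,l)}\|\,\|U_{\max(k,l)}\|\,\|\dot V_l\|\,\|U_l\|\le CM^{-0.8}M^{-0.9k}.$$
Summing the increments of $\{U,\dot Y\}$ gives
$$\|Y_b^{-1}\dot Y_b\|=\Big\|\sum_{0<l<b}U_l^{\mathsf T}\dot V_lY_l\Big\|\le CM^{-0.8}.$$

So the bounds persist, and the motion extends to all of $Q$. We obtain a smooth graph $x_1=g_z^+(x_0)$ through $z$, with $Dg^+_z=U_1$. On it, $x_b$ is constant and $\det Y_b$ varies by a factor at most 2. The state at time $b-1$ varies by at most $CM^{-0.9(b-1)}$. By (D3), the right-hand observable $\Phi_2=\phi_2(\bar s(\cdot))$ varies by at most $C/w$.

Symmetrically, there is a graph $x_0=g_z^-(x_1)$ on which the left-hand observable $\Phi_1$ varies by at most $C/w$.

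*Change of variables.* Fix $(y_1,y_0)\in Q^2$, and map $z\in G$ to $(\eta,\xi)=(g_z^+(y_0),g_z^-(y_1))$. The value $(\eta,\xi)$ determines both graphs, by uniqueness for the differential equations. Both are graphs of contractions, so they meet only once. Hence the map is injective.

It is smooth near each point of $G$. Differentiating $x_b(\eta,y_0)=x_b(z)$ gives
$$d\eta=Y_b(\eta,y_0)^{-1}Y_b(z)\,(dx_1-U_1dx_0),$$
and there is a mirror formula for $d\xi$. So the Jacobian is at least $1/8$ in modulus. With $Q'$ the 1-neighbourhood of $Q$,
$$\int_G\Phi_1\Phi_2\le8\int_{Q'}\Big(\Phi_1(y_1,\xi)+\frac Cw\Big)d\xi\int_{Q'}\Big(\Phi_2(\eta,y_0)+\frac Cw\Big)d\eta.$$
Averaging over $(y_1,y_0)$ gives the estimate conditionally on the noise. The two conditional means depend on the noise in disjoint time windows, so they are independent. ∎

## 5. Two identities that cannot hold

Fix a small $\theta>0$. We write $a\lesssim b$, or $a=\tilde O(b)$, for $|a|\le M^{C\theta}b$ with $C$ independent of $\theta$. The word "poly" denotes a polynomial of degree at most 18, with no bound on its coefficients.

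Let $x$ not be $\theta$-critical. A *model function* at $x$, on a subspace $\mathcal W\subset\mathbb R^N$, is
$$\Gamma(h)=(I+\Lambda(h))\;KV\big(x+h+Q(h)\big)^{-1}(I+\Lambda(h))^{\mathsf T},\qquad h\in\mathcal W.$$
Here $\Lambda$ is linear and $Q$ is quadratic, with real coefficients $\tilde O(M^{-1})$. For complex $|h|\le M^{-\theta}/C$, the function $\Gamma$ is holomorphic, is $\tilde O(1)$, and equals $\Psi(x+h)^{-1}+\tilde O(M^{-1})$.

**Lemma 5.** *There is a nonzero trigonometric polynomial $\mathcal N$ with the following property. Call $x$* resonant *if $|\mathcal N(x)|<M^{-\theta}$. For any fixed implied constants, small $\theta$ and large $K$, neither of the following holds for model functions at nonresonant points.*

**(F)** *The model functions $\Gamma,\Gamma'$, at $x,x'$, are defined on $\mathbb R^N$. A real matrix $B$ has norm $\sigma\in[\frac12M^{-1/2},M^{1/2}]$. With $\hat\sigma=\max(1,\sigma)$,*
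$$B\Gamma(h)B^{\mathsf T}+\Gamma'(Bh)=\mathrm{poly}+\tilde O(\hat\sigma^2M^{-2})\quad\text{for real }|h|\le M^{-3\theta}/\hat\sigma.$$

**(P)** *Nonzero subspaces $\mathcal U,\mathcal W$ have dimensions adding up to $N$, and $u\cdot w\lesssim M^{-1}$ for unit $u\in\mathcal U$, $w\in\mathcal W$. For each unit $u\in\mathcal U$,*
$$u^{\mathsf T}\Gamma(h)u=\mathrm{poly}+\tilde O(M^{-2})\quad\text{for }h\in\mathcal W,\ |h|\le M^{-3\theta}.$$

### 5.1 Proof in case (W)

We use Turán's lemma [Na]. For a sum $g$ of $n$ exponentials with real frequencies, and intervals $J\subset I$,
$$\sup_I|g|\le(C|I|/|J|)^{n-1}\sup_J|g|.\tag{T}$$
By taking limits, this extends to polynomial coefficients, a coefficient of degree $d$ counting as $d+1$ terms. So after clearing denominators, we may evaluate an approximate identity at the poles. For example, if $\alpha/\cos y=\mathrm{poly}+\tilde O(\epsilon)$ on an interval of length $\gtrsim1$, then $\alpha\lesssim\epsilon$.

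Take $\mathcal N(x)=\prod\sin(2k\cdot x)$, over integer $k$ with $0<|k|_\infty\le N$. Let $y=x+h$ and $\Psi=\operatorname{diag}(\cos y^a)$. Then
$$\Gamma=\Psi^{-1}+\Lambda\Psi^{-1}+\Psi^{-1}\Lambda^{\mathsf T}+\operatorname{diag}\Big(\frac{Q^a\sin y^a}{\cos^2y^a}\Big)-\frac{\Psi^{-1}W(y)\Psi^{-1}}K+\tilde O(M^{-2}).\tag{6}$$
Here $W_{ab}=\mu_{ab}\cos(y^a-y^b)$ for $a\ne b$, and $W_{aa}=2-\sum_{b\ne a}W_{ab}$.

**Exclusion of (F).** Let $\gamma=B_{ac}$ be an entry of largest modulus. Restrict to $h=te_c$, and write $y=x^c+t$ and $y'=x'^a+\gamma t$.

If $\sigma\le1$, then $\Gamma'(Bh)$ is quadratic up to $\tilde O(\sigma^3)$. The $(a,a)$ entry of (F) gives $1/\cos y=\mathrm{poly}+\tilde O(\sigma+M^{-1})$, so $\sigma\gtrsim1$. If $\sigma\ge1$, then $B\Gamma(h)B^{\mathsf T}$ is quadratic up to $\tilde O(\sigma^{-1})$. This gives $1/\cos y'=\mathrm{poly}+\tilde O(\sigma^{-1}+M^{-1})$, so $\sigma\lesssim1$. In both cases $1\lesssim|\gamma|\lesssim1$.

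For $a'\ne a$, the $(a,a')$ entry gives $\gamma B_{a'c}/\cos y=\mathrm{poly}+\tilde O(M^{-1})$. Hence $B_{a'c}\lesssim M^{-1}$. The $(a,a)$ entry gives
$$\gamma^2\cos y'+\cos y-\mathrm{poly}\cdot\cos y\cos y'=\tilde O(M^{-1}).$$
Using (T), evaluate this at two consecutive zeros of $\cos y$, and at two of $\cos y'$. At each of them the other cosine is $\tilde O(M^{-1})$. So both $\gamma$ and $1/\gamma$ are within $\tilde O(M^{-1})$ of nonzero integers. Therefore
$$\gamma=\pm1+\tilde O(M^{-1}),\qquad y'=\pm y+n\pi+\epsilon(t),$$
where $n$ is an integer and $\epsilon$ is affine with coefficients $\tilde O(M^{-1})$.

Let $\mathcal T$ be the space of functions $p(t)\sin y+g\cos y$, where $\deg p\le2$ and $g$ is a polynomial of bounded degree in $t,\cos y,\sin y$. On our line, $W_{cc}(x+h)-2$ is a linear combination of $\cos y$ and $\sin y$. So is $W_{aa}(x'+Bh)-2$, up to $\tilde O(M^{-1})$. Use (6), and expand $1/\cos y'$ to first order in $\epsilon$. Modulo $\mathcal T$ and $\tilde O(M^{-2})$, we find
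$$\cos^2y\;(B\Gamma(h)B^{\mathsf T})_{aa}\equiv-2/K,\qquad\cos^2y\;\Gamma'(Bh)_{aa}\equiv-2/K.$$
So (F) becomes $-4/K+p(t)\sin y+g\cos y=\tilde O(M^{-2})$.

Using (T), evaluate at four consecutive zeros of $\cos y$, and add with weights $1,3,3,1$. The sign of $\sin y$ alternates, so $p$ drops out. We get $32/K\lesssim M^{-2}$, which is false.

**Exclusion of (P).** Let $w\in\mathcal W$ have $w^a=1=\max_b|w^b|$, and put $y^b=x^b+tw^b$. Consider $N$ consecutive zeros of $\cos y^a$ with $|t|\le N\pi$. At one of them, $|\cos y^b|\ge M^{-2\theta}$ for all $b\ne a$.

Otherwise one index $b$ fails at two zeros $t$ and $t+i\pi$, with $0<i<N$. Then $iw^b=i'+O(M^{-2\theta})$ for an integer $|i'|\le i$. So $ix^b-i'x^a\in\frac\pi2\mathbb Z+O(M^{-2\theta})$, and $x$ is resonant, contrary to assumption.

For unit $u\in\mathcal U$ we have $\sum_b(u^b)^2/\cos y^b=\mathrm{poly}+\tilde O(M^{-1})$. Clear denominators and evaluate at the zero just found. This gives $u^a\lesssim M^{-1/2}$.

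Let $S$ be the set of indices at which some nonzero $w\in\mathcal W$ has a coordinate of largest modulus. The projection $\mathcal W\to\mathbb R^S$ is injective. By what we just proved, so is $\mathcal U\to\mathbb R^{S^c}$. By dimension, both are bijective. Thus $\mathcal U$ is within $\tilde O(M^{-1/2})$ of $\mathbb R^{S^c}$. By near orthogonality, $\mathcal W$ is within $\tilde O(M^{-1/2})$ of $\mathbb R^S$.

The graph is connected, so there are $a\notin S$ and $b\in S$ with $\mu_{ab}\ne0$. Take $u=e_a+\tilde O(M^{-1/2})$ in $\mathcal U$, and $w=e_b+\tilde O(M^{-1/2})$ in $\mathcal W$ with $w^b=1$. With $y=x^b+t$, formula (6) gives
$$u^{\mathsf T}\Gamma(tw)u=\frac{(u^b)^2}{\cos y}+\frac{\mu_{ab}\cos(y-x^a)}{K\cos^2x^a}+\mathrm{poly}+\tilde O(M^{-3/2}).$$
By (P) and (T), for $y\in[0,2\pi]$,
$$\mathrm{const}+\tfrac12\mu_{ab}\cos(2y-x^a)+\mathrm{poly}\cdot\cos y=\tilde O(M^{-1/2}).$$
The functions $1,\cos2y,\sin2y$ and $y^i\cos y$ ($0\le i\le18$) are linearly independent. Hence $\mu_{ab}\lesssim M^{-1/2}$, which is false. ∎

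### 5.2 Proof in case (S)

*Exact identities.* Write $\Psi=-\sum_ka_k\cos(k\cdot x+\varphi_k)\,kk^{\mathsf T}$, with $a_k\neq0$ and frequencies distinct up to sign. Let $g_d(w)$ be the maximum of $\sum|k\cdot w|$ over independent sets of $d$ frequencies. By the Cauchy–Binet formula, the $d\times d$ minors of $\Psi(x+\mathrm itw)$ are $O(e^{tg_d(w)})$ as $t\to\infty$.

For generic $w$ the weights $|k\cdot w|$ are distinct and positive, so the heaviest basis of frequencies is unique. Then
$$|\det\Psi(x+\mathrm itw)|\asymp e^{tg_N(w)},\qquad\Psi(x+\mathrm itw)^{-1}\to0.\tag{7}$$
The same argument shows that any real trigonometric sum with spanning frequencies has Hessian determinant not identically zero.

By (7) and continuity, $g_N$ is the support function of the Newton polytope of $\det\Psi$. A *face polynomial* is the part of a Fourier sum supported on a face of its Newton polytope, the whole polytope included. Let $\mathcal N$ be the product of the squared moduli of all face polynomials of $\Theta$ and of $\det\Psi$.

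Suppose $\mathcal N(x)\mathcal N(x')\ne0$. Then the first relation in (7) holds for *every* $w$, and $\Theta$ is nonconstant on every line through $x$. The same is true at $x'$. We draw three conclusions.

**(i)** *$\Psi^{-1}$ is not a polynomial on any line through $x$.* Its determinant is nonzero and tends to 0 in the imaginary direction.

**(ii)** *If $0<d=\dim\mathcal W<N$, the compression of $\Psi^{-1}$ to $\mathcal W^\perp$ is not a polynomial on $x+\mathcal W$.*

Its determinant is $\det(\Psi|_{\mathcal W})/\det\Psi$. The numerator is the Hessian determinant of $\Theta|_{x+\mathcal W}$, whose frequencies span $\mathcal W$. So it is not identically zero. By irreducibility, the frequencies of $\Theta$ outside $\mathcal W^\perp$ span a space of dimension greater than $d$. Hence $g_N(w)>g_d(w)$ for generic $w\in\mathcal W$, and the quotient tends to 0 along $x+\mathrm itw$. A nonzero polynomial cannot do this.

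**(iii)** *For $B\ne0$, neither $B\Psi(x+h)^{-1}B^{\mathsf T}$, nor $\Psi(x'+Bh)^{-1}$, nor their sum is a polynomial in $h$.*

The second function is covered by (i). If $B$ is singular, restrict the other two to $\ker B$ and use (ii). If $B$ is invertible, (i) covers the first function. If the sum were a polynomial, it would vanish by (7). Then $\Theta(x+h)+\Theta(x'+Bh)$ would have zero Hessian. Being bounded, it would be constant, which (S) excludes.

*Quantitative form.* Consider the Taylor coefficients at $h=0$, of order at least 19, of
$$(I-\Pi)\Psi(x+\Pi h)^{-1}(I-\Pi)\quad\text{and}\quad a_1^{-2}\hat B\Psi(x+a_1h)^{-1}\hat B^{\mathsf T}+a_2^{-2}\Psi(x'+a_2\hat Bh)^{-1}.\tag{8}$$
Here $\Pi\ne0,I$ is an orthogonal projection, $\|\hat B\|=1$, $a_1,a_2\ge0$ and $\max(a_1,a_2)=1$. After multiplication by powers of $\det\Psi(x)$ and $\det\Psi(x')$, these coefficients are polynomials in the parameters and in the sines and cosines of the coordinates. In particular they extend to $a_1a_2=0$.

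By (ii) and (iii), the coefficients of either family have no common zero where $\mathcal N(x)\mathcal N(x')\ne0$. By Hilbert's basis theorem, the orders $19,\dots,p_1$ suffice, for some $p_1$.

The Łojasiewicz inequality [BCR, Section 2.6] says that continuous semialgebraic functions on a compact semialgebraic set with $\{g=0\}\subset\{g'=0\}$ satisfy $|g'|^C\le C|g|$. So at nonresonant points, each function in (8) has a coefficient $\gtrsim1$ of one of these orders.

Suppose (P) holds, and let $\Pi$ project onto $\mathcal W$. By polarization, the first function in (8), call it $H$, equals $\mathrm{poly}+\tilde O(M^{-1})$ for real $|h|\le M^{-3\theta}$.

Suppose instead that (F) holds. Put $\hat B=B/\sigma$, $a_1=1/\hat\sigma$ and $a_2=\sigma/\hat\sigma$. Let $H$ be
$$a_1^{-2}\hat B\Gamma(a_1h)\hat B^{\mathsf T}+a_2^{-2}\Gamma'(a_2\hat Bh)$$
minus its affine part. Then $H=\mathrm{poly}+\tilde O(M^{-1})$ on the same ball. By Cauchy's estimates, its coefficients of orders $19,\dots,p_1$ are within $\tilde O(M^{-1})$ of those of the second function in (8).

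In both cases $H$ is holomorphic and $\tilde O(1)$ for $|h|\le M^{-2\theta}$. Take finite differences of order $p\in[19,p_1]$ with step $M^{-1/(p+1)}$. They show that the coefficients of order $p$ are $\lesssim M^{-1/(p+1)}$. For small $\theta$ this is a contradiction. ∎

## 6. Proof of the cancellation estimate

We fix the noise. The constants are chosen in the order $\theta,c,\delta,\delta_*$, each small in terms of the earlier ones. Put $q=M^{-1+\theta}$.

### 6.1 The rank of a cancellation

Shift time so that the two intervals are $[a,0]$ and $[0,b]$. On the event of Proposition 3, (D1) gives $|a|,b\ge n/(400N)$. Let $E^+$ and $E^-$ be the most contracted $N$-planes of $A_{0,b}$ and $A_{0,a}$. They are Lagrangian. If $\alpha_1,\dots,\alpha_N$ are the sines of their principal angles, then
$$\|\wedge^NA_{a,b}\|\ge\|\wedge^NA_{a,0}\|\,\|\wedge^NA_{0,b}\|\prod\alpha_i.$$
So $\min\alpha_i\le M^{-n/(200N)}$.

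Consider the $N$ numbers $m=\lfloor(\delta/7)^in/(1200N)\rfloor$, $0\le i<N$. The intervals $(\delta m,6m)$ are disjoint, and the largest $-\log_M\alpha_i$ lies in none of them. So one of them contains no $-\log_M\alpha_i$. For this $m$, small $\delta_*$, and some $r\in\{1,\dots,N\}$, the following hold.

- We have $s(-3m,0),s(0,3m)\le\delta m$.
- We have $\|A_{0,\pm l}|_{E^\pm}\|\le M^{-l+\delta m}$ for $0\le l\le3m$.
- Exactly $r$ of the $\alpha_i$ are at most $M^{-6m}$, and the others are at least $M^{-\delta m}$.

Let $\mathcal A$ be the part of the event with given $m$ and $r$. Since $m\ge n/C$ and $K$ is large, it suffices to prove
$$\operatorname{vol}\mathcal A\le C^mM^{-cm/40}.\tag{9}$$

### 6.2 Slices

Take two orbits $z,z'$ in $\mathcal A$, and solutions $u\in E^+(z)$, $u'\in E^+(z')$ with unit data at time 0. The increments of $\{u,u'\}$ are $u_l^{\mathsf T}(V_l'-V_l)u_l'$, and $\|V_l'-V_l\|\le M^l|z_0-z_0'|$. Sum up to time $3m$, and argue likewise in the past.The distance from a vector to a Lagrangian plane is its largest Wronskian with a unit vector of that plane. Hence
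$$\operatorname{dist}\big(E^\pm(z),E^\pm(z')\big)\le CM^{2\delta m}\big(|z_0-z_0'|+M^{-6m}\big).\tag{10}$$

Identify orbits with their states at a base time $o\in\{0,-3m\}$. Cover $\mathcal A$, with bounded overlap, by balls of radius $\rho=M^{o-m/2}$ centred in $\mathcal A$. Fix one ball $\mathcal D$, with centre $\bar z$. By (10), on $\mathcal A\cap\mathcal D$ the planes $E^\pm$ stay within $M^{-m/3}$ of $E^\pm(\bar z)$.

By compactness, there is a Lagrangian plane at angle at least $1/C$ from both $E^\pm(\bar z)$. Let $Y,Z$ be the matrix solutions whose data at time 0 are fixed orthonormal bases of this plane and of its orthogonal complement, with $\{Z,Y\}=I$. Then $E^\pm(z)$ is spanned by $Z+YR^\pm(z)$, with $R^\pm$ symmetric and bounded. The singular values of
$$\Delta=R^+-R^-$$
are comparable to the $\alpha_i$.

We cut $\mathcal D$ into affine *slices* parallel to a subspace $\mathcal L$ of dimension $d$.

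- If $o=0$, then $\mathcal L$ is the plane of $Y$, and $d=N$.
- The choice $o=-3m$ is used only for $r<N$. Take the span of the $d=N-r$ principal vectors of $E^-(\bar z)$ with large angles. Let $\mathcal L$ be its pullback to time $o$ along $\bar z$.

In the second case, for complex $|z-\bar z|\le2\rho$,
$$\|A_{o,0}(z)-A_{o,0}(\bar z)\|\le6mM^{2.5m}\le M^{-m/3}M^{3m-\delta m}.\tag{11}$$

Let $X_l$ be the derivative of $x_l$ along $\mathcal L$, so that $X=Y$ if $o=0$. Take Wronskians with $E^\pm(z)$ at times $\pm3m$, and use (10) and (11). On $\mathcal A\cap\mathcal D$ this gives
$$|\mathbf X_l\zeta|\ge M^{l-o-C\delta m}|\zeta|\quad(o\le l\le3m),\qquad|\mathbf Y_l\xi|\ge M^{|l|-C\delta m}|\xi|\quad(|l|\le3m).\tag{12}$$

### 6.3 Good times

A time $0<j<3m$ is *good* for $z\in\mathcal A\cap\mathcal D$ if the following hold.

- **(G1)** $|\mathbf X_{l-1}\zeta|\le2q^{j-l}|X_j\zeta|$ for all $\zeta$ and $o<l\le j$. The same holds for $Y$ and $0<l\le j$.
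- **(G2)** In each interval $(l,j]$ with $0\le l<j$, at least half the times satisfy (G1).
- **(G3)** $|u_{j+1}|\le2q|u_j|$ for all $u\in E^+$, and $x_j$ is not $\theta$-critical.

At most $C\delta m/\theta\le m/100$ times are not good. For (G1), apply (D4) with $\gamma=\theta$ to the volume deficits of the planes of $X$ and $Y$, and use (D2). These deficits are additive, and total at most $C\delta m$ by (12). Condition (G2) then follows from (D4). For (G3), use the backward volume deficit of $E^+$ and the bound on $s(0,3m)$.

When $o=0$, good negative times are defined by reflection.

**Lemma 6.** *Let $j$ be good for $z^*$, and let stars denote values at $z^*$. Parametrize the slice through $z^*$ by $h=X_j^*(z-z^*)$. There are a model function $\Gamma$ at $x_j^*$ and a polynomial $P$ of degree at most 9 such that*
$$KY_j^*R^+(z)Y_j^{*\mathsf T}=P(h)+\Gamma(h)+\tilde O(M^{-2})\tag{13}$$
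*whenever $j$ is good for $z$ and $|h|\le M^{-2\theta}$. If $o=0$, the same holds at good negative times with $-R^-$ in place of $R^+$.*

*Proof.* **Linearization.** Let $i$ satisfy (G1) at $z^*$. Let $\Omega_i$ be the set of complex $z\in z^*+\mathcal L\otimes\mathbb C$ with $H:=|X_i^*(z-z^*)|\le M^{1-3\theta}$. We claim that on $\Omega_i$, for $T\in\{X,Y\}$ and $l\le i$ as in (G1),
$$|(T_l-T_l^*)\xi|\le10HM^{-1+2\theta}q^{i-l}|T_i^*\xi|,\qquad|x_l-x_l^*|\le3Hq^{i-l}.\tag{14}$$
The first bound implies $|T_l\xi|\le3q^{i-l}|T_i^*\xi|$, and the second follows by integrating $X_l$. In particular $|x_l-x_l^*|\le1$ for $l<i$.

Let $D_{k,l}$ be the solution with $D_{k,k}=0$ and $D_{k,k+1}=I$. It satisfies $\|D_{k,l}\|\le M^{l-k-1}$, and
$$T_l-T_l^*=\sum_{k<l}D^*_{k,l}(V_k-V_k^*)T_k,$$
where the sum starts after the initial time of $T$. If (14) holds for earlier indices, this gives
$$|(T_l-T^*_l)\xi|\le9H|T_i^*\xi|\sum_{k<l}M^{l-k}q^{2(i-k)}.$$
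So (14) follows by induction.

For $i=j$ and $|h|\le1$, Cauchy's estimates now give
$$x_j=x_j^*+h+Q(h)+\tilde O(M^{-2}),\qquad Y_j^*Y_j^{-1}=I+\Lambda(h)+\tilde O(M^{-2}),\tag{15}$$
with $Q$ and $\Lambda$ as in a model function.

**The polynomial part.** On $\Omega_i$ put $R_i=-Y_i^{-1}Z_i$. The solution $Z+YR_i$ vanishes at $i$. Its Wronskian with $Y$ shows that it equals $-Y_i^{-\mathsf T}$ at $i+1$. So for consecutive times $i'<i\le j$ satisfying (G1),
$$R_i-R_{i'}=Y_i^{-1}D_{i',i}Y_{i'}^{-\mathsf T}\quad\text{on }\Omega_i\subset\Omega_{i'}.$$
By (G1), (G2) and (14),
$$\|Y_j^*(R_i-R_{i'})Y_j^{*\mathsf T}\|\le CM^{2(j-i')}\le CM^{4(j-i+1)}.$$
For the first such time $i$, similarly $\|Y_j^*R_iY_j^{*\mathsf T}\|\le CM^{2j}\le CM^{4(j-i+1)}$.

The domain $\Omega_i$ contains the ball $|h|\le M^{0.9(j-i+1)}$. So on $|h|\le1$, each of these terms is within $CM^{-5(j-i+1)}$ of its Taylor polynomial of degree 9. Summing gives $KY_j^*R_jY_j^{*\mathsf T}=P(h)+O(M^{-4})$.

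**The remainder.** Let $j$ be good for $z$, and put $U=Z+YR^+$, so that $U_j=Y_j(R^+-R_j)$. Write $U_{j+1}=GU_j$ and $Y_{j-1}=G'Y_j$, with $\|G\|,\|G'\|\le2q$. The identity $\{U,Y\}=I$ becomes $Y_j^{\mathsf T}(V_j-G-G'^{\mathsf T})U_j=I$. Hence
$$Y_j(R^+-R_j)Y_j^{\mathsf T}=U_jY_j^{\mathsf T}=V_j^{-1}+\tilde O(M^{-3}).\tag{16}$$
Together with (15), this proves (13). Reflection reverses the sign of the Wronskian, which gives the last assertion. ∎

### 6.4 Thin sets and covering

Call a subset of a $d$-dimensional ball of radius $\varrho$ *thin* if its $M^{-1/4}\varrho$-neighbourhood has volume at most $M^{-c}\varrho^d$.

**Lemma 7.** *Let $c$ be small in terms of $\theta$. Let $H$ be holomorphic and bounded by $M^2$ on $|h|\le M^{\theta/2}\varrho$. Let $\deg P\le18$ and $\epsilon\ge M^{-3}$. If $|H-P|\le\epsilon$ on a subset of the real ball $|h|\le\varrho$ that is not thin, then $|H-P|\le M^\theta\epsilon$ on the whole real ball.*

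*Proof.* Rescale to $\varrho=1$. On the ball $\mathcal B$ of radius 2, $H$ is within $M^{-3}$ of a Taylor polynomial of degree $D=D(\theta)\ge18$. Let $p$ be this polynomial minus $P$, and let $\|p\|=\sup_{\mathcal B}|p|$. On the $M^{-1/4}$-neighbourhood $S$ of the subset, $|p|\le2\epsilon+CM^{-1/4}\|p\|$.

The Remez inequality $\|p\|\le(4d|\mathcal B|/|S|)^D\sup_S|p|$ of [BG] gives
$$\|p\|\le CM^{cD}\big(\epsilon+M^{-1/4}\|p\|\big).$$
Take $c\le\theta/(2D)$. ∎

**Lemma 8.** *Let $\mathcal A'\subset\mathcal A\cap\mathcal D$ lie in one slice. Let $J\subset[m/2,3m)$ consist of at least $m/20$ times that are good for all points of $\mathcal A'$, and let $\varrho_j\in[M^{-0.6},1]$ for $j\in J$. Suppose that for each $z^*\in\mathcal A'$ and $j\in J$, the set*
$$\mathcal S(z^*,j)=\{h=X_j^*(z-z^*):\ z\in\mathcal A',\ |h|\le\varrho_j\}$$
*is thin. Then $\mathcal A'$ has $d$-dimensional volume at most $C^mM^{-cm/40}\rho^d$.*

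*Proof.* For $z\in\mathcal A'$, let $\mathcal E_j(z)$ be the ellipsoid $\{z':|X_j(z)(z'-z)|\le\varrho_j\}$. Put $\ell_j=\varrho_jM^{o-j}\le\rho$. Each $\mathcal E_j(z)$ contains the ball of radius $\ell_j$ about $z$. So for the first $j\in J$, at most $C(\rho/\ell_j)^d$ of these ellipsoids cover $\mathcal A'$.

Let $j<j'$ be consecutive in $J$, and let $z\in\mathcal A'\cap\mathcal E_j(z^*)$. By (14), $|X_{j'}(z)\zeta|\le CM^{j'-j}|X_j^*\zeta|$. So in the coordinate $h$, the ellipsoid $\mathcal E_{j'}(z)$ contains the ball about its centre of radius $\varrho_{j'}M^{j-j'}/C\le M^{-1/4}\varrho_j$. Take a maximal subset of $\mathcal S(z^*,j)$ separated at this distance. By thinness, $\mathcal A'\cap\mathcal E_j(z^*)$ is covered by $CM^{-c}(\ell_j/\ell_{j'})^d$ ellipsoids $\mathcal E_{j'}$.

For the last $j$, each ellipsoid has volume at most $M^{C\delta m}\ell_j^d$, by (12). The total volume is at most $C^mM^{-c(|J|-1)+C\delta m}\rho^d$. This suffices because $\delta\ll c$. ∎

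Below, the data $J,(\varrho_j)$ depend on the orbit but take at most $C^m$ values. We apply Lemma 8 to each value, integrate over slices, and sum over the balls $\mathcal D$. This yields (9) for the orbits concerned.

### 6.5 Conclusion

**Orbits with many resonances.** Take $o=0$. Suppose $x_j$ is resonant for more than $m/10$ times in $[m/2,3m)$. Let $J$ consist of the good ones among them, and take $\varrho_j=1$. By (15), the $M^{-1/4}$-neighbourhood of $\mathcal S(z^*,j)$ lies in $\{|\mathcal N(x_j^*+h)|\le2M^{-\theta}\}$. So the set is thin if $c$ is small, and these orbits satisfy (9). We discard them, and do the same for the mirror condition.

**Full rank, $r=N$.** Take $o=0$. For good $j\in[m,2m]$, let $k(j)$ be the negative time closest to 0 with $\|\mathbf Y_kY_j^{-1}\|\ge M^{-1/2}$. By (12), $|k(j)|=j+O(\delta m)$, and this norm is at most $M^{1/2}$.

For good $j<j'$ we have $\|Y_jY_{j'}^{-1}\|\le2q^{j'-j}$. So $k(j)$ is monotone and takes each value at most twice. Hence for at least $m/2$ times $j$, both $j$ and $k(j)$ are good and nonresonant. These times form $J$.

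For $j\in J$ and $k=k(j)$, the matrix $B=Y_kY_j^{-1}$ has norm $\sigma\in[\frac12M^{-1/2},M^{1/2}]$. Let $\varrho_j$ be the integer power of $M^\theta$ in $(M^{-3\theta}/\hat\sigma,\,M^{-2\theta}/\hat\sigma]$. We include the monotone function $k(\cdot)$ in the data, which still take at most $C^m$ values.

Since $\|\Delta\|\le CM^{-6m}$ and $|k|\le2.1m$, we have $\|KY_k^*\Delta(z)Y_k^{*\mathsf T}\|\le M^{-m}$. Apply Lemma 6 at $j$ and at $k$. With $B=B(z^*)$, we get on $\mathcal S(z^*,j)$
$$B\Gamma(h)B^{\mathsf T}+\Gamma'(Bh)=\mathrm{poly}+\tilde O(\hat\sigma^2M^{-2}).$$
If this set were not thin, Lemma 7 would give (F), contrary to Lemma 5. So (9) holds.

**Partial rank, $r<N$.** Take $o=-3m$ and $\varrho_j=M^{-2\theta}$. Let $J$ consist of the good nonresonant times in $[m,2m]$. Fix $z^*$ and $j$, and consider $z\in\mathcal A'$ with $|h|\le\varrho_j$. By (12) and (10),
$$|z-z^*|\le M^{o-j+C\delta m}\le M^{-0.45m}\rho,\qquad\|\Delta(z)-\Delta^*\|\le M^{-j+C\delta m}.\tag{17}$$

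*The past contributes only a polynomial.* By (11), the plane $A_{o,0}(z)A_{0,o}(\bar z)E^-(\bar z)$ is spanned by $Z+Y\hat R(z)$, where $\hat R$ is bounded and holomorphic on $|z-\bar z|\le2\rho$. For $z\in\mathcal A\cap\mathcal D$, the map $A_{0,o}(z)$ has norm at most $2M^{-3m+\delta m}$ on both this plane and $E^-(z)$. Their Wronskian therefore gives $\|R^--\hat R\|\le M^{-5m}$. By (17), $R^-$ is a polynomial of degree 9 in $h$, up to $O(M^{-4.5m})$. With (13), $\Delta$ is such a polynomial up to $M^{-2j+C\delta m}$.

*The constraint.* Let $\mathcal K$ be the span of the eigenvectors of $\Delta^*$ for its $r$ small eigenvalues. Write $\Delta(z)$ in blocks with respect to $\mathcal K\oplus\mathcal K^\perp$. By (17), both $\Delta_{12}$ and $\Delta_{22}^{-1}-(\Delta_{22}^*)^{-1}$ have norm at most $M^{-j+C\delta m}$.

The matrix $\Delta(z)$ has $r$ singular values of size $O(M^{-6m})$. So its Schur complement $\Delta_{11}-\Delta_{12}\Delta_{22}^{-1}\Delta_{21}$ is $O(M^{-6m})$. Consequently
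$$\Delta_{11}=\Delta_{12}(\Delta_{22}^*)^{-1}\Delta_{21}+O(M^{-3j+C\delta m})=\mathrm{poly}+O(M^{-3j+C\delta m}).$$
Put $\mathcal U=(Y_j^*)^{-\mathsf T}\mathcal K$ and $\mathcal W=X_j^*\mathcal L$, of dimensions $r$ and $N-r$. For unit $u\in\mathcal U$, the vector $\xi=Y_j^{*\mathsf T}u\in\mathcal K$ has $|\xi|\le M^j$. Evaluating $K\xi^{\mathsf T}\Delta\xi$ by (13) gives
$$u^{\mathsf T}\Gamma(h)u=\mathrm{poly}+\tilde O(M^{-2})\quad\text{on }\mathcal S(z^*,j).$$

*Near orthogonality.* Along $z^*$, let $v=(Z+YR^+)\xi$, and let $w=X\zeta$ with $|w_j|=1$. The solution $v$ differs from one in $E^-$ by $Y\Delta^*\xi$, so $|\mathbf v_o|\le M^{-3m+C\delta m}|\xi|$. Evaluating at time $o$ gives $|\{v,w\}|\le M^{-m/2}$.

By (16) and (G3), $v_j=\tilde O(M^{-1})$ and $v_{j-1}=V_jv_j-v_{j+1}=u+\tilde O(M^{-2})$. Evaluating the Wronskian at time $j-1$ now gives $u\cdot w_j\lesssim M^{-2}$.

If $\mathcal S(z^*,j)$ were not thin, Lemma 7 would therefore give (P), contrary to Lemma 5. So (9) holds in this case too. This proves Proposition 3 and completes the proof of the Theorem. ∎
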